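\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}{{\boldsymbol j}}
\newcommand{\Bl}{\mathsf B}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A Nekhoroshev type theorem for the nonlinear Schr\"odinger equation with a multiplicative potential in any dimension}
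\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
$$iu_t=-\Delta u+V(x)u+\partial_{\bar u}g(x,u,\bar u),\qquad x\in\T^d,$$
in which the potential acts by multiplication. For almost every analytic (or Gevrey) potential, of arbitrary size, we show that all analytic (or Gevrey) data of small size $\eps$ give solutions that stay of size $\eps$ in any given Sobolev space up to the time $\eps^{-|\ln\eps|^\beta}$, for some $\beta>0$. For $d\ge2$, earlier results of this kind required a convolution potential. The main step is a Diophantine estimate for the eigenvalues of $-\Delta+V$, obtained from their second variation with respect to $V$.
\end{abstract}

\tableofcontents

\section{Introduction and statements}

This paper concerns the small solutions of
\begin{equation}\label{nls}
iu_t=-\Delta u+V(x)u+\partial_{\bar u}g(x,u,\bar u),\qquad x\in\T^d=(\R/2\pi\Z)^d,\quad d\geq1,
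\end{equation}
where $V$ and $g$ are real and $g$ vanishes to third order at $u=0$. The choice $g=\pm\frac12|u|^4$ gives the Gross--Pitaevskii equation. The Hamiltonian of \eqref{nls} is
$$\int_{\T^d}\big(|\nabla u|^2+V|u|^2+g(x,u,\bar u)\big)\,dx .$$

For $d=1$ and typical $V$, stability of small solutions over times $\eps^{-r}$, with $r$ arbitrary, goes back to Bourgain \cite{Bo96} and Bambusi \& Gr\'ebert \cite{BG}. In higher dimension the theory was built for a modified equation, in which $Vu$ is replaced by a convolution $V\star u$, so that each frequency has its own parameter. This is the setting of the normal form theorems for the Schr\"odinger equation with a potential in \cite{BG,BFM} and of the KAM theorem of Eliasson \& Kuksin \cite{EK}. It is also the setting of Faou \& Gr\'ebert \cite{FG}, who reached the times $\eps^{-\sigma|\ln\eps|^\beta}$ for analytic data (see also \cite{BMP}) and proposed \eqref{nls} as the next case to treat.

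Much less is known about \eqref{nls} when $d\ge2$. Berti \& Bolle \cite{BB} construct quasi-periodic solutions under a quasi-periodic forcing, and the preprint \cite{Gr} constructs solutions whose Sobolev norms grow. The almost global existence theorem of \cite{BBGI} allows a multiplicative potential in the Klein--Gordon equation, where the mass controls the small divisors. Equation \eqref{nls} has no such parameter. To our knowledge, stability over the times $\eps^{-r}$ for typical $V$ was open in every dimension $d\ge2$. We prove it here for analytic and Gevrey data, with a time of Nekhoroshev type.

\medskip
Fix $0<\theta\le1$ and $\rho>0$. Let $\mathcal A_\rho$ be the space of functions $u=\sum u_ae^{ia\cdot x}$ with
$$\|u\|_\rho=\sum_{a\in\Z^d}e^{\rho|a|^\theta}|u_a|<\infty .$$
The analytic case is $\theta=1$. We assume that
\begin{equation}\label{g}
g=\sum_{p+q\ge3}g_{pq}(x)u^p\bar u^q,\qquad g_{qp}=\overline{g_{pq}},\qquad\|g_{pq}\|_\rho\le C^{p+q}.
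\end{equation}
Given any real $V_0\in\mathcal A_\rho$ and any $R>0$, we draw the potential as
\begin{equation}\label{pot}
V=V_0+R\sum_{a\in\Z^d_+}e^{-2\rho|a|^\theta}\big(v_a\cos a\cdot x+v_a'\sin a\cdot x\big).
\end{equation}
Here $\Z^d_+$ contains one element of each pair $\pm a\neq0$, and the $v_a,v'_a$ are independent and uniform on $[-1,1]$.

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H=-\Delta+V$. At most $Cn^{d/2}$ of them lie below $n+1$. For $n\ge1$ we can therefore fix $E_n\in[n,n+\frac12]$ at distance at least $cn^{-d/2}$ from the spectrum, and we put $E_0=-\infty$. We write $J_n(u)$ for the squared $L^2$ norm of the spectral projection of $u$ on $(E_{n-1},E_n)$.

\begin{theorem}\label{main}
There is $\beta=\beta(d,\theta)>0$ such that almost every $V$ has the following property. For every $g$ satisfying \eqref{g} and every integer $s\ge2d+3$ there are $C,\eps_0>0$ such that, if $\|u_0\|_\rho\le\eps\le\eps_0$, the solution of \eqref{nls} with datum $u_0$ exists and is smooth for
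$$|t|\le T:=\eps^{-|\ln\eps|^\beta}.$$
For these times,
\begin{equation}\label{est1}
\|u(t)\|_{H^s}\le C\eps,\qquad\sum_{n\ge1}n^s\big|J_n(u(t))-J_n(u_0)\big|\le\eps^{5/2},
\end{equation}
and
\begin{equation}\label{est2}
\sum_{a\in\Z^d}\min\big(e^{\rho|a|^\theta},T\big)\,|u_a(t)|\le|\ln\eps|^C\eps .
\end{equation}
\end{theorem}

Neither the size of $V$, nor the sign of $g$, nor gauge invariance plays a role. The theorem rests on a purely spectral statement.

\begin{theorem}\label{spec}
There is $\alpha=\alpha(d,\theta)\in(0,\frac1{100})$ such that, for almost every $V$ and all integers $N\ge N_0(V)$, the following holds. Let $r\le N^\alpha$, $\delta_1,\dots,\delta_r\in\{\pm1\}$ and $\lambda_{j_1},\dots,\lambda_{j_r}\le N^2$. If
\begin{equation}\label{small}
|\delta_1\lambda_{j_1}+\dots+\delta_r\lambda_{j_r}|<\exp\big(-N^{\theta(1-\alpha)}\big),
\end{equation}
then $\sum_{i:\,\lambda_{j_i}<E}\delta_i=0$ for every $E$ at distance at least $N^{-2d}$ from $\lambda_{j_1},\dots,\lambda_{j_r}$.
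\end{theorem}

Thus a divisor is very small only if its eigenvalues almost cancel in pairs. Such pairs occur already for $d=1$, where the gaps of an analytic potential are exponentially small. The point is the gain $\alpha>0$. Solutions are in general no more regular than $V$, so modes of size $N$ cannot be neglected at a precision better than $e^{-CN^\theta}$. Divisors of that same size would yield only a fixed power of $\eps^{-1}$. We must therefore move eigenvalues of size $N^2$ using only the coefficients $V_k$ with $|k|\ll N$. Three ideas make this possible.

\begin{itemize}
\item We use the Hessian of the divisor with respect to $V$. By B\'ezout's theorem, a small divisor has a small Hessian with high probability. The nearly degenerate eigenvalues give a contribution to the Hessian that we cannot estimate, but that has low rank. The remaining part is sparse, so most of its entries must be small.
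\item For the difference of two eigenvalues, this shows that each eigenfunction is concentrated near a single pair $\pm a$ of Fourier modes.
\item The entries of the Hessian then extend holomorphically in the wave vector $k$. We propagate their smallness from $|k|\ll N$ to $|k|\gg N$, where the expansion at infinity determines the sums $\sum\delta_i\lambda_{j_i}^n$.
\end{itemize}

Several tools come from earlier work. Bounds on algebraic complexity are used for small divisors in \cite{Bo05}. The separation of resonant lattice points in Section \ref{sloc} is a variant of arguments in \cite{FKT,Bo99,BLM}. Generic rational independence of Schr\"odinger eigenvalues, without estimates, is studied in \cite{MS}. The dynamical part adapts the $\ell^1$ framework of \cite{FG}. Like \cite{BFG,BBGI}, it combines a normal form for the low modes with a rough bound on high Sobolev norms, which we get from a modified energy in the spirit of \cite{PTV}.

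Theorem \ref{main} is weaker than the result of \cite{FG} for convolution potentials in two respects: our $\beta$ is very small, and the weight in \eqref{est2} is cut off at the level $T$. We do not treat data or potentials of finite smoothness.

\section{Setting and Hypothesis}

\subsection{Hamiltonian formalism}

The torus has total measure one. We write $e_a=e^{ia\cdot x}$, $D=-i\nabla$ and $\Bl(t)=\{a\in\Z^d:|a|\le t\}$. The $L^2$ product $\la\cdot,\cdot\ra$ is antilinear in its first argument, and $\|\cdot\|$ is its norm. Fix a constant $A$ such that $A\ge10(1+\|V\|_\rho)$ for all potentials \eqref{pot}.

For $\Omega\subset\Z^d$, let $1_\Omega$ be the projection on the Fourier modes in $\Omega$. On its range we consider
$$H_{\Omega,\kappa}=1_\Omega\big((D+\kappa)^2+V\big)1_\Omega\quad(\kappa\in\C^d),\qquad H_\Omega=H_{\Omega,0},$$
where the square is bilinear. For $S\subset\Z^d$ put $\|u\|_S=\sum_ae^{\rho\dist(a,S)^\theta}|u_a|$. Since $t\mapsto t^\theta$ is subadditive, multiplication by $V$ has norm at most $A/10$ for $\|\cdot\|_S$, as it does for $\|\cdot\|$.

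\begin{lemma}\label{decay}
(i) Let $H_\Omega\phi=\lambda\phi$, $\|\phi\|=1$, and $S=\{a\in\Omega:||a|^2-\lambda|\le A\}$. Then $\phi=U1_S\phi$ for an operator $U$ of norm at most $2$ for $\|\cdot\|$ and for every $\|\cdot\|_{S'}$. In particular $\|\phi\|_S\le2|S|^{1/2}$. Moreover $H_\Omega$ has at most $|S|$ eigenvalues in $[\lambda-1,\lambda+1]$, and $|S|\le C(1+|\lambda|)^{(d-1)/2}$.

(ii) If $Q$ is finite and $|(b+\kappa)^2-\lambda|\ge m\ge A$ for all $b\in Q$, then $(\lambda-H_{Q,\kappa})^{-1}$ has norm at most $2/m$ for the same norms.
\end{lemma}

\begin{proof}
We have $\phi=1_S\phi+(\lambda-D^2)^{-1}1_{\Omega\setminus S}V\phi$, and a Neumann series gives $U$. The count of eigenvalues follows from the min-max principle. Once $d-1$ coordinates of $a\in S$ are fixed, the last one takes boundedly many values. Part (ii) is another Neumann series.
\end{proof}

Let $(\phi_j)$ be a real orthonormal eigenbasis of $H$, and let $\la j\ra=\max(1,\lambda_j)^{1/2}$. Lemma \ref{decay} gives
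\begin{equation}\label{radial}
\sum_ae^{\rho||a|-\la j\ra|^\theta}|(\phi_j)_a|\le C\la j\ra^d .
\end{equation}
We write $u=\sum z_j\phi_j$, $z_j^+=z_j$ and $z_j^-=\bar z_j$. As $V$ is smooth, $\|u\|_{H^s}^2$ is equivalent to $\sum\la j\ra^{2s}|z_j|^2$ and to $\sum n^sJ_n$. The Hamiltonian is $\sum\lambda_j|z_j|^2+\int g$, for the bracket
$$\{F,G\}=-i\sum_j\big(\partial_{z_j^+}F\,\partial_{z_j^-}G-\partial_{z_j^-}F\,\partial_{z_j^+}G\big).$$

\subsection{Space of polynomials}

In Sections 2 and 3, $\eps$ is small and constants do not depend on it. With $L=|\ln\eps|$ and $\beta=\alpha/10$, so that $T=\exp(L^{1+\beta})$, we set
$$h=L^{1+2\beta},\quad r=\lfloor L^{2\beta}\rfloor,\quad N_1=L^{\frac{1+3\beta}\theta},\quad N=\lfloor L^{\frac{1+\alpha}\theta}\rfloor,\quad\Gamma=\exp(L^{1-\alpha^2}).$$
For any fixed $c,C>0$ and small $\eps$,
\begin{equation}\label{param}
N^C\le\Gamma\le\eps^{-c},\quad T\le\min(e^{ch},\eps^{-cr}),\quad h\le cN_1^\theta,\quad rN_1^2\le cN^2,\quad r+2\le N^\alpha.
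\end{equation}
We use the weight
$$w(t)=\min\big\{\rho t^\theta,\ 2h,\ h+\rho(N/2-t)_+^\theta\big\}.$$
It equals $2h$ on $[N_1,N/3]$ and $h$ on $[N/2,\infty)$. It also satisfies
$$\min(\rho t^\theta,h)\le w(t)\le2h,\qquad|w(t)-w(t')|\le\rho|t-t'|^\theta .$$
Hence $w(|a+b|)\le w(|a|)+w(|b|)$. Indeed, if $\rho|b|^\theta\le h$ then $w(|b|)=\rho|b|^\theta$ and the second inequality applies, and likewise for $a$. Otherwise the right side is at least $2h$. So $\|u\|_w=\sum e^{w(|a|)}|u_a|$ is an algebra norm. With $w_j=w(\la j\ra)$, \eqref{radial} gives
\begin{equation}\label{change}
\|\phi_j\|_w\le C\la j\ra^de^{w_j},\qquad|\la\phi_j,u\ra|\le C\la j\ra^de^{-w_j}\|u\|_w .
\end{equation}

Let $\Pi$ be the spectral projection on $\{\lambda_j<E_{N^2-1}\}$. Its rank is at most $CN^d$, and on its range we use the norm $|z|_w=\sum e^{w_j}|z_j|$. A homogeneous polynomial of degree $m$ on $\Ran\Pi$ is written $F=\sum F_\jb z_\jb$ with symmetric coefficients, where $\jb=((j_1,\delta_1),\dots,(j_m,\delta_m))$ and $z_\jb=\prod z_{j_i}^{\delta_i}$. Define
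$$\|F\|_*=\max_\jb|F_\jb|e^{-\sum_lw_{j_l}},\qquad\|F\|_\sharp=\max_{\jb,i}|F_\jb|e^{2w_{j_i}-\sum_lw_{j_l}}.$$

\begin{proposition}\label{poly}
If $F$ and $G$ are homogeneous of degrees $m$ and $n$, then
$$|F(z)|\le2^m\|F\|_*|z|_w^m,\qquad|dF(z)f|\le m2^m\|F\|_*|z|_w^{m-1}|f|_w,$$
$$\|\{F,G\}\|_*\le CmnN^d\|F\|_*\|G\|_\sharp,\qquad\|\{F,G\}\|_\sharp\le CmnN^d\|F\|_\sharp\|G\|_\sharp .$$
\end{proposition}

\begin{proof}
The first line follows from the definition. Before symmetrization, a coefficient of $\{F,G\}$ is a sum of at most $CN^d$ terms $\pm imnF_{\jb,(p,\delta)}G_{\boldsymbol k,(p,-\delta)}$. We use
$$|G_{\boldsymbol k,(p,-\delta)}|\le\|G\|_\sharp e^{\sum w_{k_l}-w_p},$$
and the factor $e^{-w_p}$ cancels the factor $e^{w_p}$ in the bound for $F$. For the norm $\|\cdot\|_\sharp$, we exchange $F$ and $G$ when the distinguished index belongs to $\boldsymbol k$.
\end{proof}

\subsection{Nonlinearity}

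On $\Ran\Pi$ the Hamiltonian is $H_0+P$, where $H_0=\sum\lambda_j|z_j|^2$ and $P=\sum_{m\ge3}P_m$. Each coefficient of $P_m$ is bounded by some $|\la\phi_{j_i},g_{pq}\prod_{l\ne i}\phi_{j_l}\ra|$, with $i$ arbitrary. So \eqref{g} and \eqref{change} give
\begin{equation}\label{Pm}
\|P_m\|_\sharp\le(CN^d)^m .
\end{equation}

Equation \eqref{nls} is locally well posed for small data in $H^s$, and smoothness persists while this norm stays small. Higher norms then grow at most polynomially.

\begin{lemma}\label{growth}
Let $\|u_0\|_\rho\le1$, and assume that $\|u(t)\|_{H^s}$ is small enough on $[0,T']$, with $T'\le T$. Then $M_k:=\sup_{[0,T']}\|u\|_{H^k}\le C_kT^k$ for every $k$.
\end{lemma}

\begin{proof}
Let $y=\partial_x^\mu u$ with $|\mu|=k\ge s$. Then $i\dot y=\mathcal Sy+F$, where $\mathcal Sy=Hy+g_{\bar uu}y+g_{\bar u\bar u}\bar y$ is symmetric for $\re\la\cdot,\cdot\ra$. The functions $\nabla u$ and $u_t$ are bounded. Hence $\dot{\mathcal S}$ is bounded on $L^2$, and the Gagliardo--Nirenberg inequalities give $\|F\|_{H^1}\le CM_k$. Therefore
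$$\frac d{dt}\re\la\mathcal Sy,y\ra=\re\la\dot{\mathcal S}y,y\ra+2\re\la\mathcal Sy,-iF\ra\le CM_kM_{k+1}.$$
Summing over $\mu$ gives $M_{k+1}^2\le C(1+M_k^2+TM_kM_{k+1})$, and we conclude by induction.
\end{proof}

\subsection{Non resonance condition}

The divisor of $z_\jb$ is $\omega(\jb)=\sum\delta_i\lambda_{j_i}$, so that $\{H_0,z_\jb\}=i\omega(\jb)z_\jb$. We call $\jb$ \emph{balanced} if $\sum_{i:\,\lambda_{j_i}<E_n}\delta_i=0$ for all $n$.

\begin{hypothesis}\label{NR}
For small $\eps$, every unbalanced monomial on $\Ran\Pi$ of degree at most $r+2$ satisfies $|\omega(\jb)|\ge\Gamma^{-1}$.
\end{hypothesis}

Since $N^{\theta(1-\alpha)}\le L^{1-\alpha^2}$, Theorem \ref{spec} and the choice of the $E_n$ show that this holds for almost every $V$. Theorem \ref{spec} is proved in the Appendix.

\subsection{Normal forms}

\begin{definition}
A polynomial is in normal form if all its monomials are balanced. It then commutes with every $J_n$.
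\end{definition}

Let $\mathsf ZF$ be the balanced part of $F$. Let $\mathsf SF$ be obtained from $F-\mathsf ZF$ by dividing each coefficient by $i\omega(\jb)$. In degree at most $r+2$, Hypothesis \ref{NR} gives
\begin{equation}\label{homol}
\{H_0,\mathsf SF\}=F-\mathsf ZF,\qquad\|\mathsf ZF\|_\sharp\le\|F\|_\sharp,\qquad\|\mathsf SF\|_\sharp\le\Gamma\|F\|_\sharp .
\end{equation}

\section{Proof of the main Theorem}

\subsection{Recursive equation}

We need two normal forms, one for the low modes and one for the high modes. Both come from the next lemma. Let $\mathfrak G=\bigoplus_{\nu=0}^r\mathfrak G_\nu$ be a graded Lie algebra in which brackets of grade larger than $r$ are set to zero. Let $\g\subset\bigoplus_{\nu\ge1}\mathfrak G_\nu$ be a graded subalgebra, with a norm such that $\|[X,Y]\|_\g\le\Gamma\|X\|_\g\|Y\|_\g$.

\begin{lemma}\label{abstract}
Let $\mathcal H_0\in\mathfrak G_0$, $\mathcal D\in\bigoplus_{\nu\ge1}\mathfrak G_\nu$ and $\mathcal P\in\g$. Assume that $\|\mathcal P\|_\g\le\Gamma^{-4}$ and that $\ad_{\mathcal D}$ acts on $\g$ with norm at most $\Gamma^{-4}$. Let $\mathsf S,\mathsf Z$ be linear maps of $\g$ that preserve the grade, have norms at most $\Gamma$ and $1$, and satisfy $[\mathcal H_0,\mathsf SY]=Y-\mathsf ZY$.

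Then there is $\chi\in\g$, with $\|\chi\|_\g\le2\Gamma^{-3}$, such that the following holds. If $I_0\in\mathfrak G_0$ commutes with $\mathcal H_0$, $\mathcal D$ and $\Ran\mathsf Z$, then $e^{-\ad_\chi}I_0$ commutes with $\mathcal H_0+\mathcal D+\mathcal P$.
\end{lemma}

\begin{proof}
Since $e^{\ad_\chi}$ is an automorphism, it suffices to find $Y$ such that $\chi=\mathsf SY$ satisfies $e^{\ad_\chi}(\mathcal H_0+\mathcal D+\mathcal P)=\mathcal H_0+\mathcal D+\mathsf ZY$. This equation reads
$$Y=\mathcal P+\sum_{n\ge1}\frac{\ad_\chi^n}{n!}(\mathcal D+\mathcal P)-\sum_{n\ge1}\frac{\ad_\chi^n}{(n+1)!}(Y-\mathsf ZY).$$
The part of grade $\nu$ of the right side involves only lower grades of $Y$. So the iteration started from $Y=0$ is stationary after $r$ steps. If $\|Y\|_\g\le2\|\mathcal P\|_\g$, then $\|\chi\|_\g\le2\Gamma\|\mathcal P\|_\g$ and the two sums have norm at most $C\Gamma^{-2}\|\mathcal P\|_\g$. The iteration therefore stays in this ball.
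\end{proof}

\subsection{Normal form result}

\begin{proposition}\label{low}
Let $n<N^2$ and $W_n=e^{w(\sqrt n)}$. There is a polynomial $I$ on $\Ran\Pi$ such that, for $|z|_w\le\eps^{9/10}$,
$$|I-J_n|\le C\eps^{13/5}W_n^{-2},\qquad|\{I,H_0+P\}|\le\eps^{r/2}W_n^{-2},\qquad|dI(z)f|\le|f|_wW_n^{-2}.$$
\end{proposition}

\begin{proof}
Give the grade $\nu$ to polynomials of degree $\nu+2$, and let $\|\sum F_\nu\|_\g=\sum\eps^{\nu/10}\|F_\nu\|_\sharp$. By Proposition \ref{poly}, \eqref{param}, \eqref{Pm} and \eqref{homol}, Lemma \ref{abstract} applies with $\mathcal H_0=H_0$, $\mathcal D=0$ and $\mathcal P=P_3+\dots+P_{r+2}$.

Let $I=e^{-\ad_\chi}J_n=\sum_{\nu=0}^rI_\nu$. We have $\|J_n\|_*\le CW_n^{-2}$, so Proposition \ref{poly} gives $\|I_\nu\|_*\le C\eps^{-\nu/10}W_n^{-2}$. This proves the first and third estimates. The untruncated bracket is $\{I,H_0+P\}=\sum_{\nu+\nu'>r}\{I_\nu,P_{\nu'+2}\}$. It is bounded by
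$$CN^dW_n^{-2}\sum_{\nu+\nu'>r}\eps^{-\nu/10}\big(CN^d\eps^{9/10}\big)^{\nu+\nu'+2}\le\eps^{r/2}W_n^{-2}.\qedhere$$
\end{proof}

Let $\Pi_1$ and $\Pi_>$ be the spectral projections on $\{\la j\ra\le N_1\}$ and $\{\la j\ra>N/4\}$. On $\Ran\Pi_1$ consider the vector field $X(\zeta)=-iH\zeta-i\Pi_1g_{\bar u}(\zeta)$.

\begin{proposition}\label{high}
Let $T'\le T$. Assume that on $[0,T']$ the curve $\zeta(t)\in\Ran\Pi_1$ satisfies $|\zeta|_w\le\eps^{9/10}$ and $\|\dot\zeta-X(\zeta)\|\le e^{-h/2}$. Let $v(t)\in\Ran\Pi_>$ be a smooth solution of
\begin{equation}\label{eqv}
i\dot v=Hv+\Pi_>\big(g_{\bar uu}(\zeta)v+g_{\bar u\bar u}(\zeta)\bar v\big)+F.
\end{equation}
Then $\|v(t)\|\le C\|v(0)\|+CT\sup\|F\|$ on $[0,T']$.
\end{proposition}

\begin{proof}
With $\mathbf v=(v,\bar v)$ and $\sigma=\mathrm{diag}(1,-1)$, the equation is
$$\dot{\mathbf v}=-i\sigma(H+B(\zeta))\mathbf v+O(\|F\|).$$
Here $B(\zeta)=\sum_{\nu\ge1}B_\nu(\zeta)$ is self-adjoint and $B_\nu$ has degree $\nu$. Write also $X=\sum_{\nu\ge0}X_\nu$, with $X_\nu$ of degree $\nu+1$. For $\nu\geq1$, the norms of the coefficients of $B_\nu$ and $X_\nu$ add up to at most $N^{C\nu}$.

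In grade $\nu$, let $\g$ consist of the homogeneous polynomials $\sum Y_\jb z_\jb$ of degree $\nu$ on $\Ran\Pi_1$ whose coefficients are operators on $(\Ran\Pi_>)^2$ that are bounded in every Sobolev norm. The norm is $\eps^{\nu/10}\sum\|Y_\jb\|_{L^2\to L^2}$, summed over the grades. Let $\mathfrak G$ be generated under commutators by $\g$, $\sigma$, the derivations $X_\nu\cdot\nabla$ (of grade $\nu\geq1$) and
$$\mathcal H_0=X_0\cdot\nabla+i\sigma H .$$
Put $\mathcal D=\sum_{\nu=1}^rX_\nu\cdot\nabla$ and $\mathcal P=i\sigma\sum_{\nu=1}^rB_\nu$, and let $\mathsf Z$ keep the diagonal blocks.

On an off-diagonal block $Yz_\jb$, $\ad_{\mathcal H_0}$ acts by $Y\mapsto\pm i(HY+YH\mp\omega(\jb)Y)$. We have $H\ge N^2/16\ge|\omega(\jb)|$ by \eqref{param}. So this map has the inverse
$$Y\mapsto\mp i\int_0^\infty e^{\pm\tau\omega(\jb)}e^{-\tau H}Ye^{-\tau H}d\tau,$$
of norm at most $1$. This defines $\mathsf S$.

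Lemma \ref{abstract} with $I_0=\sigma$ gives a polynomial $I(\zeta)$ with $\|I(\zeta)-\sigma\|\le\frac12$. In $\frac d{dt}I(\zeta)+[i\sigma(H+B),I]$ only the terms of degree larger than $r$ and the contribution of $\dot\zeta-X(\zeta)$ remain. Its norm is thus at most $\eps^{r/2}+\eps^{-1}e^{-h/2}\le1/T$. As $H+B$ is self-adjoint, $\mathcal N=\re\la\sigma\mathbf v,I\mathbf v\ra$ satisfies
$$\tfrac12\|\mathbf v\|^2\le\mathcal N\le\tfrac32\|\mathbf v\|^2,\qquad\dot{\mathcal N}\le CT^{-1}\mathcal N+C\|F\|\mathcal N^{1/2}.$$
Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Bootstrap argument}

We prove Theorem \ref{main} for $t\ge0$; negative times are treated in the same way. By \eqref{radial},
\begin{equation}\label{init}
|z_j(0)|\le C\eps\la j\ra^de^{-\rho\la j\ra^\theta}.
\end{equation}
Let $[0,T']\subset[0,T]$ be an interval on which
\begin{equation}\label{boot}
|\Pi u|_w\le\eps^{9/10},\qquad\|(1-\Pi)u\|_{H^s}\le e^{-6h/5}.
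\end{equation}
These inequalities are strict at $t=0$ and they keep $\|u\|_{H^s}$ small. It is enough to improve both by a factor $2$.

\emph{Low modes.} We have $w_j=h$ on $\Ran(1-\Pi)$, so \eqref{change} gives $\|(1-\Pi)u\|_w\le Ce^{-h/5}$. Hence $\Pi u$ solves the equations of $H_0+P$ with the forcing $f=-i\Pi(g_{\bar u}(u)-g_{\bar u}(\Pi u))$, and $|f|_w\le N^Ce^{-h/5}$. By Proposition \ref{low} and \eqref{param},
\begin{equation}\label{actions}
|J_n(u(t))-J_n(u_0)|\le C\eps^{13/5}W_n^{-2}\qquad(n<N^2).
\end{equation}
With \eqref{init}, this gives $|\Pi u|_w\le N^C\eps$, which improves the first bound.

\emph{High modes.} Put $\zeta=\Pi_1u$ and $v=\Pi_>u$. By \eqref{boot} and the definition of $w$,
$$\|u-\zeta-v\|_{L^\infty}\le N^Ce^{-2h},\qquad\|v\|_{L^\infty}\le N^Ce^{-h}.$$
So $\zeta$ satisfies the assumptions of Proposition \ref{high}. By Taylor's formula, $v$ solves \eqref{eqv} with $\|F\|\le N^Ce^{-2h}+\|\Pi_>g_{\bar u}(\zeta)\|$.

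To bound the last term, use the algebra norm defined by the subadditive weight $\min(\rho t^\theta,2h)$, which equals $w$ on $[0,N_1]$. In that norm $\zeta$ is small, and so is $g_{\bar u}(\zeta)$. Its Fourier modes $|a|>N/8$ therefore contribute at most $e^{-2h}$. By \eqref{radial}, the other modes contribute at most $C\sum_{\la j\ra>N/4}\la j\ra^de^{-\rho(\la j\ra/2)^\theta}\le e^{-2h}$. Also $\|v(0)\|\le e^{-2h}$ by \eqref{init}.

Proposition \ref{high} now gives $\|v\|\le e^{-3h/2}$. By Lemma \ref{growth} and interpolation,
$$\|(1-\Pi)u\|_{H^s}\le C\|v\|^{9/10}\|u\|_{H^{10s}}^{1/10}\le CT^se^{-27h/20}\le\tfrac12e^{-6h/5}.$$

Thus \eqref{boot} and \eqref{actions} hold on $[0,T]$. Since $\sum_{n<N^2}n^sW_n^{-2}\le C$, we obtain \eqref{est1}. Finally $\|u\|_w\le N^C\eps$, which implies \eqref{est2}.\qed

\appendix
\section{Proof of the non resonance hypothesis}

We prove Theorem \ref{spec}. From now on $N$ and $r$ are unrelated to $\eps$, and $N$ is large. Constants depend only on $d,\theta,\rho,R$ and $A$. We fix
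$$c_0=\frac{(6d+12)^{-2d-1}}{100d},\qquad\gamma=\frac{c_0\theta}2,\qquad\alpha=\frac\gamma{100},\qquad\ell_*=N^{\frac1{10d}},$$
and we write $\eta_K=\exp(-20\rho K^\theta)$.

\subsection{The Hessian of a small divisor}

\begin{lemma}\label{bezout}
For $i\le r$, let $A_i,B_i$ be Hermitian matrices of size at most $n$, and let $\mu_i(t)$ be the $p_i$-th eigenvalue of $A_i+tB_i$. Put $f=\sum\delta_i\mu_i$ with $\delta_i=\pm1$. Then $f$ is analytic outside a finite set, and for $\eta,y>0$
$$\big|\{t\in\R:\ |f(t)|\le\eta,\ |f''(t)|\ge y\}\big|\le Crn^{r+1}\sqrt{\eta/y}.$$
\end{lemma}

\begin{proof}
Let $P_i(t,\mu)$ be the square-free part of $\det(\mu-A_i-tB_i)$. Its discriminant in $\mu$ has at most $n^2$ zeros. Away from them $\mu_i$ is analytic, $\partial_\mu P_i\ne0$ on its graph, and $\mu_i''=Q_i/(\partial_\mu P_i)^3$ for a polynomial $Q_i$ of degree at most $3n$.

On each of the resulting intervals, $f''\mp y$ vanishes identically or has isolated zeros. An isolated zero gives an isolated solution $(t,\mu_1,\dots,\mu_r)\in\C^{r+1}$ of
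$$P_1=\dots=P_r=0,\qquad\sum_i\delta_iQ_i\prod_{l\ne i}(\partial_\mu P_l)^3=\pm y\prod_l(\partial_\mu P_l)^3 .$$
By B\'ezout's theorem there are at most $3rn^{r+1}$ such solutions for each sign. So, up to finitely many points, $\{|f''|\ge y\}$ is a union of at most $Crn^{r+1}$ intervals on which $f''\ge y$ or $f''\le-y$. By convexity, $\{|f|\le\eta\}$ has measure at most $C\sqrt{\eta/y}$ in each of them.
\end{proof}

Consider finite sets $\Omega_i=-\Omega_i\subset\Z^d$ with at most $n$ elements, indices $p_i$, and signs $\delta_i$, for $i\le r$. Let $\mu_i$ be the $p_i$-th eigenvalue of $H_{\Omega_i}$. This operator commutes with complex conjugation, and $\varphi_i$ denotes any real unit eigenfunction for $\mu_i$. Let $G_i$ be $(\mu_i-H_{\Omega_i})^{-1}$ on the orthogonal complement of the eigenspace in $\Ran1_{\Omega_i}$, extended by zero. Set
$$f(V)=\sum_i\delta_i\mu_i,\qquad\mathcal K(k',k)=\sum_i\delta_i\la e_{k'}\varphi_i,G_ie_k\varphi_i\ra .$$

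\begin{lemma}\label{hessian}
Let $K\ge1$. Outside an event of probability at most $CK^{2d}rn^{r+1}e^{-3\rho K^\theta}$,
\begin{equation}\label{implic}
|f(V)|\le\eta_K\quad\Longrightarrow\quad|\mathcal K(k',k)|\le\eta_K^{1/2}\ \text{ for }0<|k|,|k'|\le K .
\end{equation}
\end{lemma}

\begin{proof}
Only finitely many random coefficients matter. Outside a proper algebraic subset of their space, the number of distinct eigenvalues of each $H_{\Omega_i}$ is maximal, so multiplicities are locally constant. There $f$ is analytic, and second order perturbation theory gives
$$d^2f(V)[W,W']=2\sum_i\delta_i\la W\varphi_i,G_iW'\varphi_i\ra$$
for real $W,W'$ and any choice of the $\varphi_i$.

Suppose that \eqref{implic} fails. By polarization, $|d^2f(V)[W,W]|\ge c\eta_K^{1/2}$, where $W$ is one of the functions $\cos k\cdot x$, $\sin k\cdot x$ with $k\in\Z_+^d\cap\Bl(K)$, or a sum of two of them. There are at most $CK^{2d}$ such directions. The corresponding coefficients of $V$ are uniform on intervals of length at least $Re^{-2\rho K^\theta}$. Apply Lemma \ref{bezout} on the lines parallel to $W$. By Fubini's theorem each direction contributes a probability at most $Crn^{r+1}e^{2\rho K^\theta}\eta_K^{1/4}$.
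\end{proof}

The operators $G_i$ may be huge. The next lemma replaces them by local resolvents. Given $\ell\ge1$ and $a_i\in\Z^d$, put
$$Q_i^0=\{\pm a_i\}+\Bl(\ell),\qquad Q_i=\{\pm a_i\}+\Bl(2\ell),\qquad\varphi_i^0=1_{Q_i^0}\varphi_i,$$
\begin{equation}\label{Fq}
F_q(\kappa)=\sum_i\delta_i\big\la e_q\varphi_i^0,(\mu_i-H_{Q_i,\kappa})^{-1}\varphi_i^0\big\ra,\qquad q\in\Bl(\ell).
\end{equation}
Call $k\in\Z^d$ \emph{admissible} if $\ell<|k|\le K-\ell$ and $||b+k|^2-\mu_i|\ge A$ for all $i$ and all $b\in Q_i$. Let $\mathsf P_i$ be the spectral projection of $H_{\Omega_i}$ on $[\mu_i-1,\mu_i+1]$, and let $\mathcal R=1+\sum_i\operatorname{rank}\mathsf P_i$.

\begin{lemma}\label{rank}
Assume that $Q_i+\Bl(K)\subset\Omega_i$. Assume also that $e^{-\rho\ell^\theta}$, all $\|\varphi_i-\varphi_i^0\|$, and all $|\mathcal K(k',k)|$ with $0<|k|,|k'|\le K$ are at most $\tau$. Then for each $q\in\Bl(\ell)$,
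$$|F_q(k)|\le Cr\ell^{d/2}\mathcal R\tau$$
for all admissible $k$, with at most $Cr\ell^d\mathcal R$ exceptions.
\end{lemma}

\begin{proof}
For admissible $k$ let $\psi_{i,k}=e_k(\mu_i-H_{Q_i,k})^{-1}\varphi_i^0$. Its Fourier support lies in $Q_i+k$. Lemma \ref{decay}(ii) gives $\|\psi_{i,k}\|\le1$ and $\|\psi_{i,k}\|_{Q_i^0+k}\le C\ell^{d/2}$. So the part of $V\psi_{i,k}$ outside $Q_i+k$ is $O(\ell^{d/2}\tau)$, and
$$(\mu_i-H_{\Omega_i})\psi_{i,k}=1_{\Omega_i}e_k\varphi_i+O(\ell^{d/2}\tau).$$
Applying $G_i(1-\mathsf P_i)$, which has norm at most $1$, we get
$$G_ie_k\varphi_i-\psi_{i,k}\in\Ran\mathsf P_i+O(\ell^{d/2}\tau).$$
Consider the matrix $\mathcal K_0(k',k)=\sum_i\delta_i\la e_{k'+q}\varphi_i^0,\psi_{i,k}\ra$, indexed by admissible points. By the last display, it differs from $\mathcal K(k'+q,k)$ by a matrix of rank less than $\mathcal R$ and by entries $O(r\ell^{d/2}\tau)$. Since $|\mathcal K|\le\tau$, every $\mathcal R\times\mathcal R$ submatrix of $\mathcal K_0$ is within $C_1r\ell^{d/2}\mathcal R\tau$ of a singular matrix, in operator norm.

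On the other hand, $\mathcal K_0(k,k)=F_q(k)$, and $\mathcal K_0(k',k)=0$ unless $k-k'\in\bigcup_i\{0,\pm2a_i\}+\Bl(4\ell)$. This symmetric set has at most $C_2r\ell^d$ points. Suppose that more than $C_2r\ell^d\mathcal R$ admissible points had $|F_q(k)|>C_1r\ell^{d/2}\mathcal R\tau$. We could then select $\mathcal R$ of them, one after the other, so that the submatrix is diagonal. This contradicts the previous paragraph.
\end{proof}

\subsection{Localization of the eigenfunctions}\label{sloc}

\begin{proposition}\label{loc}
Almost surely, for all large $N$, the following holds. For every unit eigenfunction $\phi$ of $H_{\Bl(4N)}$ with eigenvalue $\lambda\le2N^2$, there is $a\in\Z^d$ such that $||a|^2-\lambda|\le A$ and
$$\|\phi-1_{\{\pm a\}+\Bl(\ell_*)}\phi\|\le\exp(-N^\gamma).$$
\end{proposition}

\begin{proof}
\emph{Step 1: choice of a scale.} Consider $a,a'\in\Bl(2N)$ such that
\begin{equation}\label{pair}
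||a|^2-|a'|^2|\le2A,\qquad|a-a'|\ge\ell_*/2,\qquad|a+a'|\ge\ell_*/2 .
\end{equation}
Then $|a|,|a'|\ge\ell_*/5$. Put $t_m=N^{c_0(6d+12)^m}$ for $0\le m\le2d+1$, so that $t_{2d+1}=\ell_*^{1/10}$. Let $M_m(a)$ be the real span of
$$\{k\in\Bl(t_m):\ ||a+k|^2-|a|^2|\le4A\}.$$
These spaces increase with $m$. So there is $m\le2d$ with $M_m(a)=M_{m+1}(a)$ and $M_m(a')=M_{m+1}(a')$. Set $\ell=t_m^{d+2}$ and $K=\ell^3$, so that $K^2=t_{m+1}\le\ell_*^{1/10}$.

The space $M_m(a)$ has a basis of integer vectors $k$ with $|k|\le t_m$ and $|k\cdot a|\le t_m^2$. Its Gram determinant is at least $1$, so the vectors of the dual basis have length at most $t_m^{d-1}$. The projection of $a$ on $M_m(a)$ thus has length at most $dt_m^{d+1}$. For $k\in M_m(a)$, the inequality $||k|^2+2k\cdot a|\le4A$ then forces $|k|\le Ct_m^{d+1}$. Hence
\begin{equation}\label{isolated}
|b-a|\le K^2\ \text{ and }\ ||b|^2-|a|^2|\le4A\quad\Longrightarrow\quad|b-a|\le\ell/2 ,
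\end{equation}
and the same holds for $-a$ and $\pm a'$.

The sets $\Omega_1=\{\pm a\}+\Bl(K^2)$ and $\Omega_2=\{\pm a'\}+\Bl(K^2)$ do not depend on $V$. There are at most $N^C$ choices of $a,a',p_1,p_2$, and $K\ge N^{c_0}$. By Lemma \ref{hessian} and the Borel--Cantelli lemma, we may assume that \eqref{implic} holds for $f=\mu_1-\mu_2$ for all these choices.

\emph{Step 2: separation of eigenvalues.} We claim that if $\mu_1$ is within $2A$ of $|a|^2$ and $\mu_2$ is within $2A$ of $|a'|^2$, then
\begin{equation}\label{sep}
|\mu_1-\mu_2|>\eta_K .
\end{equation}
Suppose not. By \eqref{isolated} and Lemma \ref{decay}(i), Lemma \ref{rank} applies with $a_1=a$, $a_2=a'$, $\mathcal R\le C\ell^d$ and $\tau=O(N^{-\infty})$. So $F_0(k)=O(N^{-\infty})$ for all but $C\ell^{2d}=o(K^d)$ admissible $k$.

For a small $c>0$, at least half of the points $k\in\Bl(K/2)$ satisfy
\begin{equation}\label{transv}
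|k\cdot b|\ge cK|b|\qquad\text{for }b\in\{a,\ a',\ a-a',\ a+a'\}.
\end{equation}
These points are admissible, because $||b+k|^2-\mu_i|\ge cK|a|$ for $b\in Q_i$. Fix one that is not exceptional.

Let $\mathsf s$ be the Fourier multiplier equal to $\pm1$ on $\pm a+\Bl(2\ell)$. Then $H_{Q_1,k}-\mu_1=Z+Y$, with
$$Z=2(k\cdot a)\,\mathsf s,\qquad Y=(H_{Q_1}-\mu_1)+|k|^2+2k\cdot(D-\mathsf sa).$$
We insert the identity
$$(Z+Y)^{-1}=Z^{-1}-Z^{-1}YZ^{-1}+Z^{-1}Y(Z+Y)^{-1}YZ^{-1}$$
in \eqref{Fq}. Since $\varphi_1^0$ is real, the odd multipliers $\mathsf s$ and $D-\mathsf sa$ have expectation zero. Since the two balls are far apart, $(H_{Q_1}-\mu_1)\mathsf s\varphi_1^0=O(N^{-\infty})$, and therefore $\|Y\mathsf s\varphi_1^0\|\le CK^2$. This gives
$$\la\varphi_1^0,(\mu_1-H_{Q_1,k})^{-1}\varphi_1^0\ra=\frac{|k|^2}{4(k\cdot a)^2}+O\big(K|a|^{-3}\big).$$
The same formula holds for $a'$, so
$$F_0(k)=\frac{|k|^2\,\big(k\cdot(a'-a)\big)\big(k\cdot(a'+a)\big)}{4(k\cdot a)^2(k\cdot a')^2}+O\big(K|a|^{-3}\big).$$
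By \eqref{pair} and \eqref{transv}, the main term has modulus at least $c|a-a'||a+a'||a|^{-4}\ge c\ell_*|a|^{-3}$. As $K=o(\ell_*)$, we get $|F_0(k)|\ge N^{-3}$. This contradiction proves \eqref{sep}.

\emph{Step 3: conclusion.} Let $S$ be the set attached to $\phi$ in Lemma \ref{decay}(i). Since $\|1_S\phi\|\ge\frac12$, there is $a\in S$ with $|\phi_a|\ge N^{-d}$. Suppose that some $a'\in S$ satisfies \eqref{pair} and $|\phi_{a'}|\ge\exp(-N^{2\gamma})$. Take $K,\Omega_1,\Omega_2$ from Step 1, and note that $N^{2\gamma}\le K^\theta$.

Let $\chi=1_{\{\pm a\}+\Bl(K^2/2)}$. Then $(H_{\Omega_1}-\lambda)\chi\phi=1_{\Omega_1}[V,\chi]\phi$. This is a sum of terms $V_{b-b'}\phi_{b'}e_b$ in which $b$ and $b'$ lie on opposite sides of a sphere of radius $K^2/2$ about $\pm a$. By \eqref{isolated}, such points satisfy $|b-b'|+\dist(b',S)\ge K^2/3$. Hence
$$\|(H_{\Omega_1}-\lambda)\chi\phi\|\le N^de^{-\rho(K^2/3)^\theta}\le\tfrac12\eta_K\|\chi\phi\|.$$
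The same argument applies to $a'$. So $H_{\Omega_1}$ and $H_{\Omega_2}$ both have an eigenvalue within $\eta_K/2$ of $\lambda$, which contradicts \eqref{sep}.

Thus $1_S\phi$ is supported in $S'=\{\pm a\}+\Bl(\ell_*/2)$, up to an error $N^d\exp(-N^{2\gamma})$. We conclude with the formula $\phi=U1_S\phi$, since $U$ is bounded for $\|\cdot\|$ and $\|\cdot\|_{S'}$.
\end{proof}

\subsection{Proof of Theorem \ref{spec}}

Take $\Omega_i=\Bl(4N)$, $K=N^{1-2\alpha}$ and $\ell=\ell_*$. The number of choices of $r\le N^\alpha$, $(p_i)$ and $(\delta_i)$ is at most $\exp(CN^\alpha\ln N)$, and so is the factor $K^{2d}rn^{r+1}$ in Lemma \ref{hessian}. By the Borel--Cantelli lemma, almost surely \eqref{implic} holds for all these choices when $N$ is large. Fix such a potential, for which Proposition \ref{loc} also holds, and assume \eqref{small}.

By \eqref{radial}, the truncation of $\phi_{j_i}$ to $\Bl(4N)$ is an approximate eigenfunction. So $H_{\Bl(4N)}$ has an eigenvalue $\mu_i$ with $|\mu_i-\lambda_{j_i}|\le e^{-\rho N^\theta}$, and then $|\sum\delta_i\mu_i|\le\eta_K$. Lemma \ref{rank} applies with the points $a_i$ of Proposition \ref{loc}, with $\tau=\exp(-N^\gamma)$, and with $\mathcal R\le CrN^{d-1}$. Hence
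\begin{equation}\label{latt}
|F_q(k)|\le N^C\exp(-N^\gamma)\qquad\text{for all }q\in\Bl(\ell)
\end{equation}
at every admissible $k$, with at most $Cr^2\ell^{2d}N^{d-1}\le N^{d-3/4}$ exceptions.

\medskip
\emph{Step 1: from the lattice to a polydisc.} For $b\in Q_i$ and $\kappa\in\C^d$ we have, with one of the two signs,
\begin{equation}\label{symbol}
(b+\kappa)^2-\mu_i=\kappa\cdot(\kappa\pm2a_i)+O\big(\ell(N+|\kappa|)\big).
\end{equation}
Choose $\kappa_0=(t,0,\dots,0)$ with $t\in[K/4,K/2]$ at distance at least $K/(20r)$ from the first coordinates of all the $\pm2a_i$. Then $|\kappa_0\cdot(\kappa_0\pm2a_i)|\ge N^{2-5\alpha}/80$. Let $\Lambda=N^{1-6\alpha}$. On the polydisc of center $\kappa_0$ and radius $\Lambda$, the quantity \eqref{symbol} has modulus at least $N$. So $F_q$ is holomorphic there, $|F_q|\le1$, and all lattice points of the polydisc are admissible.

Let $\mathcal U$ be the concentric polydisc of radius $\Lambda/10$, and let $M=\lfloor N^{\gamma/2}\rfloor$. Then $\mathcal U$ contains $c(\Lambda/M)^d>N^{d-3/4}$ disjoint lattice cubes with $M^d$ points. One of them contains no exception to \eqref{latt}. On that cube $|F_q|\le e^{-M}$.

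We use the following fact in one variable. Let $F$ be holomorphic with $|F|\le1$ on a disc of radius $\Lambda$. Suppose that $|F|\le e^{-y}$ at $m=\lfloor y/(3\ln N)\rfloor$ integers of the concentric disc of radius $\Lambda/10$, and that $m$ is large. On the smaller disc, Lagrange interpolation with Hermite's remainder formula gives
$$|F|\le mN^me^{-y}+2(2/9)^m\le e^{-m}.$$
Applying this to the $d$ variables in turn, we obtain
\begin{equation}\label{polyd}
|F_q|\le\exp(-N^{\gamma/3})\qquad\text{on }\mathcal U .
\end{equation}

\emph{Step 2: from the polydisc to infinity.} Let $\xi\in\R^d$ with $|\xi-\kappa_0|_\infty\le\Lambda/20$. Put $\hat\xi=\xi/|\xi|$ and $F(\zeta)=F_q(\zeta\hat\xi)$. The main term of \eqref{symbol} is now $\zeta(\zeta\pm2a_i\cdot\hat\xi)$, and its zeros lie in $[-4N,4N]$. If $\im\zeta\ge N^{3/4}$ or $|\zeta|\ge10N$, it has modulus at least $N^{3/4}|\zeta|$, which dominates the error. So $F$ is holomorphic and bounded by $1$ in these two regions.

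By \eqref{polyd}, $|F|\le\exp(-N^{\gamma/3})$ on a segment of length $\Lambda/20$ of the line $\im\zeta=N^{3/4}$. Consider the arc $\{|\zeta|=20N,\ \im\zeta\ge10N\}$. Seen from this arc, the segment has harmonic measure at least $c\Lambda/N=cN^{-6\alpha}$ in the half-plane above the line. Seen from $|\zeta|=40N$, the arc has harmonic measure at least $c$ in $\{|\zeta|>20N\}$. Since $\gamma/3-6\alpha>\gamma/4$, the two constants theorem gives
\begin{equation}\label{circle}
|F(\zeta)|\le\eta:=\exp(-N^{\gamma/4})\qquad\text{for }|\zeta|=40N .
\end{equation}

\emph{Step 3: the expansion at infinity.} For large $\zeta$ we have
$$(H_{Q_i,\zeta\hat\xi}-\mu_i)^{-1}\varphi_i^0=\sum_{p\ge0}\zeta^{-p-2}u_{i,p},$$
where $u_{i,-1}=0$, $u_{i,0}=\varphi_i^0$ and
$$u_{i,p}=-2(\hat\xi\cdot D)u_{i,p-1}-(H_{Q_i}-\mu_i)u_{i,p-2}.$$
Call a quantity \emph{negligible} if it is at most $N^{Cr^2}\eta$. By \eqref{circle} and Cauchy's inequalities, $\sum_i\delta_i\la e_q\varphi_i^0,u_{i,p}\ra$ is negligible for $p\le2r$.

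Let $H^\flat$ be $H$ with $V$ replaced by its truncation to the modes $|a|\le\sqrt\ell$. Then $H-H^\flat$ and $(H^\flat-\mu_i)\varphi_i^0$ have norm at most $\eta$. Define differential operators, \emph{independent of $i$}, by $\mathcal L_{-1}=0$, $\mathcal L_0=1$ and
$$\mathcal L_p=-2(\hat\xi\cdot D)\mathcal L_{p-1}-[H^\flat,\mathcal L_{p-2}].$$
By induction, for $p\le2r$,
\begin{equation}\label{Lp}
\mathcal L_p=(-2\hat\xi\cdot D)^p+\sum_{|\nu|<p,\ |k|\le p\sqrt\ell}c_{p,\nu,k}\,e_kD^\nu,\qquad\sum_{\nu,k}|c_{p,\nu,k}|\le N^{Cr^2},
\end{equation}
because each step raises the order by at most one and multiplies the sum of the coefficients by at most $N^{Cr}$.

Since $4r^2\sqrt\ell\le\ell/2$, the functions $\mathcal L_p\varphi_i^0$ and $H^\flat\mathcal L_p\varphi_i^0$ have Fourier support in $Q_i$. The identity $(H^\flat-\mu_i)\mathcal L_p=[H^\flat,\mathcal L_p]+\mathcal L_p(H^\flat-\mu_i)$ then shows by induction that $u_{i,p}-\mathcal L_p\varphi_i^0$ is negligible. Therefore
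\begin{equation}\label{sumrule}
\sum_i\delta_i\la e_q\varphi_i^0,\mathcal L_p\varphi_i^0\ra\ \text{ is negligible for }p\le2r,\ |q|\le\ell .
\end{equation}

\emph{Step 4: the moments.} Put $m_\nu(q)=\sum_i\delta_i\la e_q\varphi_i^0,D^\nu\varphi_i^0\ra$ and
$$\mathfrak m_p=\max\big\{|m_\nu(q)|:\ |\nu|\le p,\ |q|\le\ell-2rp\sqrt\ell\big\},\qquad\mathfrak m_{-1}=0 .$$
Let $p\le2r$ and $|q|\le\ell-2rp\sqrt\ell$. By \eqref{Lp} and \eqref{sumrule},
$$\Big|\sum_i\delta_i\la e_q\varphi_i^0,(\xi\cdot D)^p\varphi_i^0\ra\Big|\le N^{Cr^2}(\eta+\mathfrak m_{p-1})$$
for all $\xi$ in a cube of side $\Lambda/10>2r$. The sum is a homogeneous polynomial of degree $p$ in $\xi$. For $|\nu|=p$, its finite difference of order $\nu$ with unit steps equals $p!\,m_\nu(q)$. Hence $\mathfrak m_p\le N^{Cr^2}(\eta+\mathfrak m_{p-1})$, and $\mathfrak m_{2r}\le N^{Cr^3}\eta$.

For $n\le r$, the operator $(H^\flat)^n$ is a combination of the $e_kD^\nu$ with $|\nu|\le2r$ and $|k|\le\ell/2$, whose coefficients add up in modulus to at most $N^{Cr^2}$. Moreover $\la\varphi_i^0,(H^\flat)^n\varphi_i^0\ra-\lambda_{j_i}^n$ is negligible. As $3\alpha<\gamma/5$, we conclude that
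\begin{equation}\label{moments}
\Big|\sum_i\delta_i\lambda_{j_i}^n\Big|\le\exp(-N^{\gamma/5})\qquad\text{for }0\le n\le r .
\end{equation}

\emph{Step 5: counting.} Let $E$ be as in the theorem. Take a rectangle $\mathcal C\subset\{|\zeta|\le CN^2\}$ that encloses exactly those $\lambda_{j_i}$ which are less than $E$, and that stays at distance at least $N^{-2d}$ from all the $\lambda_{j_i}$. With $\varpi(\zeta)=\prod_i(\zeta-\lambda_{j_i})$, define
$$\mathsf p(t)=\frac1{2\pi i}\oint_{\mathcal C}\frac{\varpi(\zeta)-\varpi(t)}{(\zeta-t)\,\varpi(\zeta)}\,d\zeta .$$
This is a polynomial of degree less than $r$, with coefficients at most $N^{Cr}$. Its value at $\lambda_{j_i}$ is $1$ if $\lambda_{j_i}<E$ and $0$ otherwise. By \eqref{moments},
$$\Big|\sum_{i:\,\lambda_{j_i}<E}\delta_i\Big|=\Big|\sum_i\delta_i\,\mathsf p(\lambda_{j_i})\Big|\le N^{Cr}\exp(-N^{\gamma/5})<1 .$$
The left side is an integer, so it vanishes.\qed

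\end{document}
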